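\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\st}{\mathrm{st}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{fact}{Fact}[section]

\begin{document}
\begin{center}
{\Large\bf Symplectic Flexibility up to Volume\\ in the Presence of an Overtwisted End}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
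We prove that on a connected manifold of dimension at least $8$ with one overtwisted concave end, symplectic forms satisfy the parametric $h$-principle with compact support, even when the total volume is finite. Hence symplectic forms on a closed manifold with one overtwisted conical singularity are classified by homotopy data, and volume is the only obstruction to packing such a manifold by balls, ellipsoids or polydiscs.
\end{abstract}

\section{Introduction}

Let $(X,\omega)$ be a symplectic manifold of dimension $2n$. An {\em overtwisted end} of $X$ is a proper symplectic embedding of $((-\infty,0]\times Y,d(e^s\alpha))$, where $Y$ is closed and connected and $\ker\alpha$ is an overtwisted contact structure \cite{E1,BEM}. Such an end appears when a symplectic cobordism is completed along an overtwisted concave boundary. For $n\geq3$ one can also be created in any symplectic manifold. By \cite{CMP}, a Darboux ball $B$ can be replaced by a punctured ball $B^*$ which is standard near $\partial B$ and has an overtwisted end at the puncture (see also \cite{CKS}). We call $B^*$ a {\em singular ball}. It has the same volume as $B$, where volume always means the integral of $\omega^n$.

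Eliashberg \cite{E2} stated, and Yau \cite{Y} proved, that an overtwisted contact 3-manifold has zero contact homology; the appendix to \cite{Y} sketches Eliashberg's own argument. The same holds in all dimensions \cite{BvK,CMP}, and the rest of symplectic field theory vanishes with it \cite{BN}. Holomorphic curves can escape through an overtwisted end, so the proofs of Gromov's packing inequalities \cite{Gr1} and of the non-uniqueness of symplectic forms \cite{M2} break down. The vanishing theorem does not tell us whether the statements themselves break down. Vanishing of the invariants need not imply flexibility: there are tight contact manifolds with zero contact homology \cite{Av,ALZ}.

The closest earlier results are two theorems of Eliashberg and Murphy. In \cite{EM1} they proved an $h$-principle for Lagrangian embeddings with a loose concave end. In \cite{EM2} they proved that an almost symplectic cobordism of dimension at least $6$ with overtwisted concave boundary and non-empty convex boundary carries a Liouville structure. The latter is an existence theorem. It says nothing about uniqueness, and the contact form on the convex boundary is not prescribed, so the volume is not controlled.

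We shall prove existence and uniqueness with no convex boundary and no loss of volume. Let $\sigma$ be a closed 2-form on a manifold $X$ which is symplectic outside a compact set. Put
\begin{align*}
\cS&:=\{\text{symplectic forms }\sigma+d\beta\text{ with }\beta\text{ compactly supported}\},\\
\cA&:=\{\text{nondegenerate 2-forms equal to }\sigma\text{ outside a compact set}\}.
\end{align*}
Families in these spaces are smooth and are supported, together with their primitives $\beta$, in a common compact set. If $\cA\neq\emptyset$, its elements orient $X$, and $\int_X\sigma^n\in(-\infty,+\infty]$ is defined. By Stokes' theorem this number is positive if $\cS\neq\emptyset$.

\begin{theo}\label{main}
Let $X$ be connected, without boundary and of dimension $2n\geq 8$, and let $\sigma$ have an overtwisted end. If $\cA\neq\emptyset$ and $\int_X\sigma^n>0$, then the inclusion $\cS\to\cA$ is a weak homotopy equivalence.
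\end{theo}

Nothing is assumed about the other ends of $X$, and there need not be any. The theorem thus classifies symplectic caps of overtwisted contact manifolds, and symplectic forms on closed manifolds with a given overtwisted conical singularity. In particular, one singular ball erases the difference between any two formally equivalent forms, such as those of \cite{M2}.

\begin{cor}\label{closed}
Let $\omega_0,\omega_1$ be cohomologous symplectic forms on a closed connected manifold of dimension at least $8$ which are homotopic as nondegenerate forms. Arrange by an isotopy that they agree near a Darboux ball $B$, which may be arbitrarily small. After $B$ is replaced by $B^*$, the two forms are related by a compactly supported isotopy.
\end{cor}

Call an equidimensional embedding $e:(Z,\omega_Z)\to(X,\omega)$ {\em formally symplectic} if $de$ is homotopic through bundle isomorphisms to a symplectic one and $e^*\omega-\omega_Z$ is exact. The homotopy and the primitive are required to have compact support.

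\begin{cor}\label{emb}
Let $(X,\omega)$ be connected, of dimension at least $8$, with an overtwisted end. Let $e:Z\to X$ be a formally symplectic embedding of a compact manifold, with $X\setminus e(Z)$ connected. Then $e$ is isotopic to a symplectic embedding if and only if $\vol Z<\vol X$. In particular, a finite disjoint union of compact star-shaped domains of $\C^n$ embeds symplectically in $X$ if and only if its volume is less than $\vol X$.
\end{cor}

Theorem \ref{main} is false in dimension $4$; see the introduction of \cite{EM2}. We leave dimension $6$ open. The only obstacle there is that the theorem of \cite{EM1} assumes infinite Gromov width when $n=3$.

The proof starts from convex integration, used as in McDuff \cite{M1}, which gives a closed form that is symplectic outside finitely many holes. We bring volume to the holes along neighborhoods of Lagrangian cylinders, by a variant of inflation \cite{LM}. The cylinders come from \cite{EM1}, which gives no control on the size of their neighborhoods. We regain control by using scaled copies of two fixed models that contain singular balls, and we remove these balls by the flexibility theorem of Cieliebak and Eliashberg \cite{CE}. The volume needed is first borrowed from an auxiliary infinite tube. It is then paid back in finitely many steps, each of which collects a definite fraction of the volume of $X$.

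The paper is arranged as follows. Section \ref{ends} collects what we need about overtwisted ends, and Section \ref{boxes} sets up inflation. Sections \ref{long} and \ref{tube} treat the auxiliary case of a manifold containing an infinite tube. Section \ref{finite} proves the estimate in finite volume, and Section \ref{proof} deduces the results stated above.

\section{Overtwisted ends}\label{ends}

From now on $n\geq4$ and $m:=n-1$. The symbol $(\Omega,\omega)$ denotes a connected symplectic $2n$-manifold without boundary which has an overtwisted end. No completeness is assumed. Unless we say otherwise, submanifolds and domains miss a sufficiently deep part of each overtwisted end, and we pass to deeper parts without comment. We often remove from $\Omega$ a properly embedded submanifold of codimension at least $2$, or a closed domain with connected boundary. Both operations keep $\Omega$ connected.

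\begin{defn}
A proper embedding $e:L\to\Omega$ of a connected $n$-manifold is {\em formally Lagrangian} if $de$ is joined to a Lagrangian monomorphism by a compactly supported homotopy of monomorphisms, and $e^*\omega$ has a compactly supported primitive.
\end{defn}

The homotopy lifting property gives the following.

\begin{fact}\label{lift}
If $e_\tau$ is an isotopy, $e_0$ is Lagrangian, and all $e_\tau$ are Lagrangian outside a fixed compact set, then $e_1$ satisfies the first of these two conditions.
\end{fact}

We use three known theorems.

\begin{theo}[\cite{CMP,MNPS}]\label{cmp}
In an overtwisted contact manifold of dimension $2n-1\geq5$, the standard Legendrian unknot is loose, and so is every Legendrian sphere disjoint from an overtwisted disc. Moreover, $[0,1]\times S^{2n-1}$ carries a Weinstein structure with overtwisted negative boundary and standard positive boundary.
\end{theo}

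\begin{theo}[\cite{CE}, Corollary 14.2]\label{ce}
A flexible Weinstein structure on a product cobordism of dimension greater than $4$ is homotopic to one without critical points.
\end{theo}

\begin{theo}[\cite{EM1}, Theorem 2.2]\label{em}
Let $n\geq4$. A formally Lagrangian embedding which meets the overtwisted end in a cylinder $(-\infty,0]\times\Lambda$ over a loose Legendrian sphere is isotopic, with compact support, to a Lagrangian embedding.
\end{theo}

In Theorem \ref{em}, the primitive of $e^*\omega$ provides the relative action class that appears in \cite{EM1}. We fix a cobordism as in Theorem \ref{cmp} and cancel any critical points of index $0$. The singular ball $B^*$ is obtained by completing its negative end, adding a collar and scaling, so that the Liouville form is the radial one near $\partial B$.

The first lemma uses a capping trick of Murphy \cite{Mu}.

\begin{lem}\label{lag}
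Every formally Lagrangian embedding $e:L\to\Omega$ agrees outside a compact set with a Lagrangian embedding.
\end{lem}

\begin{proof}
The standard unknot $\Lambda\subset Y$ bounds a smoothly unknotted Lagrangian disc $\Delta\subset(-\infty,0]\times Y$ which is cylindrical near its boundary. Pull a small disc $D\subset L$ along an arc into the end, so that $e(L)$ meets the end exactly in $e(D)=\Delta$. The formal data follow this isotopy. The homotopy of monomorphisms can be made constant near $D$, since the Stiefel manifold $V_{2n,n}$ is simply connected and $U(n)$ is connected. The primitive is closed near $D$, so it can be made zero there.

Replace $\Delta$ by $(-\infty,0]\times\Lambda$ and apply Theorems \ref{cmp} and \ref{em}. The result is cylindrical below some level, where we close it up with a translate of $\Delta$.
\end{proof}

The second lemma says that one overtwisted end can absorb any number of singular balls. It is based on the vertical connected sum of \cite{CMP}.

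\begin{lem}\label{absorb}
Let $\Omega^*$ be obtained by replacing disjoint Darboux balls $B_1,\dots,B_N\subset\Omega$ with singular balls. There is a union $\Gamma\subset\Omega^*$ of $N$ disjoint properly embedded lines, running from the old end to the new ones, and a symplectomorphism $\Omega^*\setminus\Gamma\to\Omega$ which is the identity outside the union of the old end, the balls and a compact set.
\end{lem}

\begin{proof}
Choose a point of each $\partial B_i$ whose backward Liouville trajectory in $B_i^*$ runs into the new end. Join these points to $\{0\}\times Y$ by disjoint arcs which are tangent to the Liouville fields near their endpoints.

Let $V$ be the abstract Weinstein manifold made of $(-\infty,0]\times Y$, the balls $B_i$, and one 1-handle for each arc. Define $V^*$ in the same way from the $B_i^*$, and let hats denote completions. By the isotropic neighborhood theorem, a neighborhood $\mathcal N\subset\widehat V$ of the end, the balls and the cores of the handles is identified with an open subset of $\Omega$. Let $\Gamma\subset\widehat V^*$ be the union of the stable manifolds of the $N$ handles.

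No trajectory runs from another critical point of $V^*$ to these handles, so we may give them the lowest critical values. Let $W$ be the part of $V^*$ above them. It is a Weinstein cobordism from the connected sum of $Y$ and $N$ overtwisted spheres to $\partial_+V$. Its completion at both ends is $\widehat V^*\setminus\Gamma$.

Smoothly, $W$ is the connected sum of $[0,1]\times Y$ and $N$ copies of $[0,1]\times S^{2n-1}$ along arcs joining the two boundaries, so it is a product. Take an overtwisted disc in $Y$ away from the endpoints of the arcs. Its forward flow meets no stable manifold. Hence every attaching sphere of $W$ misses an overtwisted disc in its level set, and $W$ is flexible.

By Theorem \ref{ce} and the arguments of Gray and Moser, $\widehat V^*\setminus\Gamma$ is symplectomorphic to the symplectization of $\partial_+V$, by a map which is the tautological one near $+\infty$. The same holds for $\widehat V$, whose handles cancel. We obtain a symplectomorphism $\Psi:\widehat V^*\setminus\Gamma\to\widehat V$ equal to the identity near $+\infty$.

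Let $\phi_*^T$ and $\phi^T$ be the two Liouville flows. For $T\geq0$ they agree outside the balls. So for large $T$ the symplectomorphism $\phi^{-T}\circ\Psi\circ\phi_*^T$ is the identity outside a closed neighborhood of the end, the balls and the cores which lies in $\mathcal N$. Extend it by the identity.
\end{proof}

\section{Boxes, gates and inflation}\label{boxes}

Let $\T:=\R^m/\Z^m$. Give $\R^2\times\T\times\R^m$ the coordinates $(x,y,q,p)$ and the form $dx\wedge dy+\omega_{\st}$, where $\omega_\st=\sum dp_i\wedge dq_i$. Write
\[
Q_r(a):=a+[-r,r]^m,\qquad Q_r:=Q_r(0),\qquad N(Q):=\T\times Q .
\]
Setting $p_i=\pi|w_i|^2$ identifies $N((0,\infty)^m)$ with the complement of the coordinate hyperplanes in $\C^m$. The letter $I$ always denotes a compact interval.

A {\em box over} a cube $Q$ is a product $J\times I\times N(Q)$, where $J$ is any interval. Its {\em area} is $|J|\,|I|$. Its {\em core} is the Lagrangian cylinder $J\times\T$ over the centers of $I$ and $Q$. A {\em box in $\Omega$} is a proper symplectic embedding of a box. When $J$ has an open finite end, $\Omega$ will be the complement of a closed set to which the box is attached.

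\begin{lem}\label{lines}
\begin{enumerate}
\item Let $Z$ be a finite disjoint union of boxes in $\Omega$. Let $\Gamma$ be a finite disjoint union of properly embedded lines, possibly running into the ends, with $Z\cap\Gamma$ compact. Then a compactly supported Hamiltonian isotopy moves $Z$ off $\Gamma$.
\item Let $\Omega^*$ be as in Lemma \ref{absorb}. Given finitely many disjoint boxes in $\Omega^*$, there are disjoint boxes in $\Omega$ which have the same domains and agree with them outside compact sets.
\end{enumerate}
\end{lem}

\begin{proof}
A box is a tubular neighborhood of its core, which has codimension $n$. So a compactly supported smooth isotopy moves $\Gamma$ off $Z$. An isotopy of an arc relative to its ends extends to a compactly supported Hamiltonian isotopy if the area swept out is zero at all times. This can be arranged by a $C^0$-small change, letting short pieces of the arc coil into thin helices. The inverse isotopy proves (1). For (2), move the boxes off the lines of Lemma \ref{absorb} and apply the symplectomorphism of that lemma.
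\end{proof}

\begin{defn}
A {\em gate} is a proper symplectic embedding into $\Omega$ of $G=(0,\ell]\times I\times P$, where the cross-section $P$ is some $N(Q)$ or a closed round ball $B\subset\C^m$ centered at $0$. Put $G_u:=G\cap\{x\leq u\}$.

A {\em channel at depth} $u\in[0,\ell)$ is a box $(u,u+T]\times I'\times N(Q')$ in $\Omega\setminus G_u$ which coincides with the inclusion of $G$ near $x=u$.
\end{defn}

\begin{defn}
A {\em profile} is a function $f=h(p)v(y)$, with $h,v\geq0$, supported in the interior of $I\times P$ and, if $P$ is a ball, away from the coordinate hyperplanes. A 1-form $\beta$ on $\Omega$ {\em supplies} $f$ if, for some $\epsilon>0$, it equals $f\,dy$ on $G_\epsilon$, it vanishes outside the union of $G_\epsilon$ and a compact set, and $\omega+s\,d\beta$ is symplectic for all $s\in[0,1]$.
\end{defn}

Such a form takes volume from $\Omega$ and sends it out through the gate. Our version of inflation is the following.

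\begin{lem}\label{flux}
Suppose we have finitely many disjoint channels at depth $u>0$, over cubes $Q^j$ and with areas $S_j$. Let $f=hv$ be a profile with
\[
\sum_{j:\ p\in\Int Q^j}S_j>h(p)\int v\,dy\qquad\text{for all }p\in\supp h .
\]
\begin{enumerate}
\item The profile $f$ is supplied by a form supported in $G_u$ and the channels.
\item If $f\geq T$ on $I'\times N(Q')$, then there is a channel $(0,T]\times I'\times N(Q')$ at depth $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose functions $\psi_j(p)\in[0,1]$ supported in $\Int Q^j$ with $\sum S_j\psi_j>h\int v$ on $\supp h$. Put $h_j:=hS_j\psi_j/\sum_i S_i\psi_i$. Then $\sum h_j=h$ and $\max h_j\int v<S_j$.

Write the $j$-th channel as $(u,u+T_j]\times I_j\times N(Q^j)$. Choose $v_j\geq0$ supported in $\Int I_j$ with $\int v_j=\int v$. On $(0,u]\times I$ let $\nu_j$ be a closed 1-form which vanishes near $\partial I$, equals $v\,dy$ near $x=0$, and equals $v_j\,dy$ near $x=u$. Continue it along the channel as $\varphi_j(x)v_j(y)\,dy$, where $\varphi_j$ decreases from $1$ to $0$. We can make $\max|\varphi_j'v_j|$ as close to $S_j^{-1}\int v$ as we like, and so arrange that $h_j|\varphi_j'v_j|<1$.

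Let $\beta:=\sum h_j\nu_j$. The $h_j$ depend only on $p$, so $dh_i\wedge dh_j\wedge\omega_\st^{m-1}=0$. Therefore
\begin{equation}\label{top}
(\omega+s\,d\beta)^n=n\Big(dx\wedge dy+s\sum h_j\,d\nu_j\Big)\wedge\omega_\st^m .
\end{equation}
On $G_u$ all the $d\nu_j$ vanish, and on the $j$-th channel only the $j$-th term is present. So (\ref{top}) is positive, which proves (1).

For (2), replace $\beta$ on $G_\epsilon$ by $\chi(x)f\,dy$, where $\chi$ increases from $0$ near $x=0$ to $1$ near $x=\epsilon$. The forms $\omega+s\,d\beta$ remain symplectic, and $\beta$ now has compact support. By Moser's argument it suffices to find the channel for $\omega+d\beta$. On $G_\epsilon$ this form is $d(x+\chi f)\wedge dy+\omega_\st$. In the coordinate $x+\chi f$, the set $G_\epsilon$ contains the required box.
\end{proof}

We shall divide boxes into boxes over much smaller cubes, losing only a fixed fraction of the area.

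\begin{lem}\label{rooms}
Let $A$ be a compact subset of an open set $O\subset\R^m$. For every small $d>0$ there are finitely many disjoint sets $I_j\times Q_{3d}(a_j)\subset\Int I\times O$, with $|I_j|=|I|/(2\cdot7^m)$, such that the cubes $\Int Q_d(a_j)$ cover $A$.
\end{lem}

\begin{proof}
Let the $a_j$ be the points of $d\Z^m$ with $Q_{d/2}(a_j)\cap A\neq\emptyset$. Choose $7^m$ disjoint subintervals of $\Int I$, and assign them according to the class of $a_j$ modulo $7d\Z^m$.
\end{proof}

Finally we need tori of large action in small regions. Put $z=x+iy$ and $\rho=\pi|z|^2$. The {\em action} of an isotropic embedding of $\T$ is the class in $H^1(\T;\R)=\R^m$ of $\lambda:=\frac12(x\,dy-y\,dx)+\sum p_i\,dq_i$. For $\mathbf k\in\Z^m$ and $\theta=\langle\mathbf k,q\rangle$, the map
\[
T_{\mathbf k}(z,q,p):=(e^{2\pi i\theta}z,\ q,\ p-\rho(z)\mathbf k)
\]
preserves $\lambda$. Let $\iota$ be an area-preserving embedding into $\C$ of a disc centered at $0$. Then $\Theta_\iota:=T_{\mathbf k}\circ(\iota\times\mathrm{id})\circ T_{-\mathbf k}$ is a symplectic embedding which preserves actions. With $z':=\iota(e^{-2\pi i\theta}z)$, it is given by
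\begin{equation}\label{helix}
\Theta_\iota(z,q,p)=\big(e^{2\pi i\theta}z',\ q,\ p+(\rho(z)-\rho(z'))\mathbf k\big).
\end{equation}
Join the inclusion to $\iota$ by area-preserving germs $\iota_\tau$ at $0$ with $\iota_\tau(0)=\tau\iota(0)$, and put $\rho_\tau:=\rho(\iota_\tau(0))$. For any $p_0$, the maps
\begin{equation}\label{germs}
(z,q,p)\mapsto\Theta_{\iota_\tau}(z,q,p+\rho_\tau\mathbf k),\qquad\tau\in[0,1],
\end{equation}
are germs of symplectic embeddings along the torus $\{z=0,\ p=p_0\}$. They start at the identity and carry this torus into $\{\rho=\rho_\tau,\ p=p_0\}$. Its action becomes $p_0+\rho_\tau\mathbf k$.

\section{Long channels}\label{long}

A {\em tube} in $\Omega$ is a proper symplectic embedding of $[0,\infty)\times I\times B$, with $B\subset\C^m$ a ball. In this section we show that a tube can supply every profile. The idea is that a Lagrangian cylinder gives a long channel over a cube of unknown size, and that a fixed model doubles the cube while using a part of the gate proportional to its size.

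\begin{defn}
Let $G$ be a gate with cross-section $N(Q)$, and let $Z$ be a box in $\Omega\setminus G$ over $Q$ whose interval $J$ is closed on the left. They are {\em linked} if a formally Lagrangian embedding of $(0,1)\times\T$ in $\Omega\setminus(G\cup Z)$ smoothly joins the right end of the core of $G$ to the left end of the core of $Z$, respecting the coordinate $q$.
\end{defn}

Lemma \ref{lag} and the Lagrangian neighborhood theorem give the following.

\begin{fact}\label{bridge}
Let $G$ and $Z$ be linked, over a cube with center $a$. For small $\epsilon$, their restrictions to $Q_\epsilon(a)$ extend to a symplectic embedding of $\Sigma\times N(Q_\epsilon(a))$. Here $\Sigma$ consists of the two rectangles and a thin strip joining them, and the part over the strip lies outside $G\cup Z$.
\end{fact}

The model lives in the domain
\[
\cT:=\big([0,1]\times[-1,1]\times N(Q_3)\big)\cup\big([0,\infty)\times[-1,1]\times N(Q_1)\big).
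\]

\begin{lem}\label{worm}
Let $a\in Q_2$. After a locally finite family of singular balls is inserted in $\Int\cT$, there is, for some $\epsilon\in(0,1)$, a proper symplectic embedding of $[0,\infty)\times[-\epsilon,\epsilon]\times N(Q_\epsilon(a))$ which is the inclusion near $x=0$ and lies in the interior for $x>0$.
\end{lem}

\begin{proof}
Take $\iota(z)=z+1/10$, so that $\rho_1=\pi/100$. Choose $\mathbf k$ with $p_0:=a-\rho_1\mathbf k\in\Int Q_1$. Extend the germs (\ref{germs}) to a diffeotopy with compact support in $\{|z|<1/4,\ p\in\Int Q_1\}$. Let $\psi$ be the product of the translates of its time-one map to $x=2,3,4,\dots$.

Let $p(x)\in\Int Q_3$ equal $a$ near $x=0$ and $p_0$ for $x\geq1/2$. Put
\[
e(x,q):=\psi(x,0,q,p(x)).
\]
Near each of the tori $x=0,2,3,\dots$ the embedding $e$ is Lagrangian, and each of these tori has action $a$. Consider the cells
\[
\mathcal C_1:=\psi(\Int\cT\cap\{0<x<2\}),\qquad
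\mathcal C_i:=\psi(\Int\cT\cap\{i<x<i+1\})\quad(i\geq2).
\]
The part of $e$ in each cell is formally Lagrangian. Indeed, Fact \ref{lift} gives the first condition, and $e^*\lambda-\sum a_i\,dq_i$ is a primitive of $e^*\omega$ which is exact near both ends.

Insert a singular ball away from $e$ in $\mathcal C_1$ and another in $\mathcal C_2$, and apply Lemma \ref{lag} in these two cells. Near the dividing tori, the identity and $\psi$ provide Weinstein neighborhoods. Extend these over the two new cylinders, and copy the contents of $\mathcal C_2$ to all later cells by translation. By periodicity one $\epsilon$ works along the whole cylinder.
\end{proof}

\begin{lem}\label{E}
There is a constant $C_1=C_1(n)$ with the following property. If a gate $G$ over $Q_{3d}(a)$ has area at least $C_1d$ and is linked to a box of infinite length, then $G$ has channels at depth $0$ over $Q_d(a)$ of arbitrarily large area.
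\end{lem}

\begin{proof}
By translations and a map $(x,y)\mapsto(x/\mu,\mu y)$ we may assume that $a=0$ and $I=[-2,2]$. Fix once and for all finitely many models from Lemma \ref{worm}, say $M$ of them, whose open cubes $\Int Q_{\epsilon_j}(a_j)$ cover $Q_2$. Put
\[
u(c):=(2M+1)(2d-c),
\]
and choose $C_1$ so that $\ell>u(0)$. We claim that for $c=2^{-i}d$, $i\geq0$, there are channels of every length at depth $u(c)$ with cross-section $[-1,1]\times N(Q_c)$. The case $c=d$ gives the lemma, since a channel can be continued backwards inside $G$.

For small $c$ the claim follows from Fact \ref{bridge}. The part $x>u(c)$ of $\Sigma$ has infinite area, so it contains an area-preserving copy of any rectangle $(u(c),u(c)+T]\times[-1,1]$, standard near its left side.

Assume the claim for some $c\leq d/2$, and take a very long channel at depth $u(c)$. Its union with $G_{u(c)}$ carries the coordinates $(x,y,q,p)$. The maps
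\[
(x,y,q,p)\mapsto\Big(u(c)+2Mc(x-1),\ y_j+\frac{y}{2M},\ q,\ cp\Big)
\]
multiply the symplectic form by $c$. For suitable $y_j$ they place long initial parts of the $M$ models disjointly in this union. Insert the finitely many singular balls involved.

We obtain $M$ disjoint channels at depth $u(c)-2Mc=u(2c)+c$. Their areas are as large as we like, and their open cubes cover $Q_{2c}$. By Lemma \ref{lines}(2), applied to $\Omega\setminus G_{u(2c)+c}$, such channels also exist without the singular balls. Now Lemma \ref{flux}(2), applied to the gate $G\setminus G_{u(2c)}$ of $\Omega\setminus G_{u(2c)}$, proves the claim for $2c$.
\end{proof}

\begin{prop}\label{supply}
Suppose that $\Omega$ contains a tube and, disjoint from it, a gate $G$ whose cross-section is a ball $B$ no larger than that of the tube. Then every profile is supplied.
\end{prop}

\begin{proof}
Restrict and rescale the tube so that it has the same $I$ and $B$ as the gate. Join the two along an arc to get a proper smooth embedding $e$ of $(0,\infty)\times I\times B$ which is symplectic on both end pieces. Relative to these pieces, $de$ is homotopic to a symplectic isomorphism, because $SO(2n)/U(n)$ is simply connected. The difference between $e^*\omega$ and the standard form is exact relative to them, because the relative $H^2$ vanishes.

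Apply Lemma \ref{rooms} to $\supp h$, with $d$ small. The sets $(\ell/2,\ell]\times I_j\times N(Q_{3d}(a_j))$ are gates of $\Omega\setminus G_{\ell/2}$ of area at least $C_1d$. The map $e$ links them disjointly to boxes of infinite length. Apply Lemma \ref{E} to them one after another. Each time, work in the complement of the channels already built and of the gates, links and boxes not yet used. Lemma \ref{flux}(1) finishes the proof.
\end{proof}

\section{Manifolds containing a tube}\label{tube}

\begin{prop}\label{withtube}
Theorem \ref{main} holds if $(X,\sigma)$ contains a tube.
\end{prop}

Let $\eta_t\in\cA$, $t\in D^k$, $k\geq0$, be a family which lies in $\cS$ near $\partial D^k$. We must deform it into $\cS$. All homotopies below are constant near $\partial D^k$ and outside a compact subset of $X$.

Since $X$ is open and connected, it has a function $g$ without critical points. Let $\cM\supset\cA$ be the space of 2-forms $\zeta$ which equal $\sigma$ outside a compact set and satisfy $\zeta^{n-1}\wedge dg\neq0$ everywhere. Fix a positive volume form $\mathrm{v}$. For $\zeta\in\cM$ define a function $\mu$ and a nowhere zero vector field $R$ by $\zeta^n=\mu\,\mathrm v$ and $i_R\mathrm v=n\,dg\wedge\zeta^{n-1}$. For every 1-form $\vartheta$,
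\begin{equation}\label{linear}
(\zeta+\vartheta\wedge dg)^n=(\mu+\vartheta(R))\,\mathrm v ,
\end{equation}
and $\zeta+\vartheta\wedge dg$ has the same field $R$ as $\zeta$.

It is enough to deform $\eta_t$ into $\cS$ {\em within $\cM$}. Indeed, by (\ref{linear}) such a homotopy becomes a homotopy in $\cA$ when we add $\vartheta\wedge dg$, with $\vartheta$ supported near the compact set $\{\mu\leq0\}$, and with $\vartheta(R)$ nonnegative and large on that set.

The first step is a foliated form of an observation of McDuff \cite{M1}.

\begin{lem}
The family $\eta_t$ is homotopic in $\cM$ to a family $\omega_t=\sigma+d\beta_t$.
\end{lem}

\begin{proof}
The condition $(\sigma+d\beta)^{n-1}\wedge dg\neq0$ is an open relation on the 1-jet of $\beta$. Along a principal subspace with covector $\tau$, the 2-form varies as $\zeta+\tau\wedge\gamma$, where $\gamma$ is an arbitrary covector. The expression $(\zeta+\tau\wedge\gamma)^{n-1}\wedge dg$ is affine in $\gamma$. Its linear part is the product of $\gamma$ with a fixed $(2n-2)$-form, that is, contraction with a bivector, so it has even rank.

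The complement of the relation in the principal subspace is therefore empty, or everything, or an affine subspace of codimension at least $2$. So the relation is ample. Open ample relations satisfy the relative parametric $h$-principle (\cite{Gr2}; \cite{EMi}, Theorem 18.4.1).
\end{proof}

Next we push the set $\{\mu_t\leq0\}$ along $R_t$ into small holes.

\begin{lem}\label{holes}
After a further exact homotopy in $\cM$, there are finitely many disjoint closed balls $E_b\subset X$ with the following data. Each $b$ comes with a closed ball $U\subset\Int D^k$ and a smooth family of embeddings of $K=[-1,1]\times I\times B$ in $\Int E_b$, $t\in U$. Here $B$ is smaller than the cross-section of the tube, and $\Int B$ contains a set $N(Q)$. Moreover:
\begin{enumerate}
\item On $K$ we have $y=g$ and $\omega_t=dF_t\wedge dy+\omega_\st$, and $R_t$ is a positive multiple of $\partial_x$.
\item We have $\mu_t>0$ outside the open sets $O_b\subset X\times D^k$ given by $(-1,1)\times\Int I\times N(\Int Q)\times\Int U$.
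\end{enumerate}
\end{lem}

\begin{proof}
We first find the charts. Let $x$ be a local function with $R_tx>0$. For large $C$ the form $\omega_t+C\,dx\wedge dg$ is symplectic near a given point. Complete $y=g$ to Darboux coordinates $(x'_t,y,w_t)$ for it. Then $(x,y,w_t)$ are coordinates satisfying (1), with $F_t=x'_t-Cx$. After translating $w_t$, we may take $I,B,U$ arbitrarily small and have the given point lie over $N(\Int Q)$.

Cover the compact set $\mathcal B:=\{\mu_t\leq0\}\subset X\times\Int D^k$ by finitely many compact sets $\mathcal B_i$ of the following kind. There are a number $\delta>0$ and coordinate charts with first coordinates $x_i$, such that every point of $\mathcal B_i$ starts a forward $R_t$-segment of diameter greater than $\delta$ which lies in the $i$-th chart and along which $R_tx_i>0$.

We choose balls $E_b$ of diameter less than $\delta$ by induction on $i$. A segment starting in $\mathcal B_i$ is connected, so it has an interior point outside the disjoint balls already chosen. At that point take a small disc in a level of $x_i$ which misses those balls. Take also a chart as above, with $x=x_i$, whose slice $I\times B$ lies inside the disc for all $t\in U$. The segments of all nearby points of $X\times D^k$ cross this slice within $\Int I\times N(\Int Q)$. Finitely many such discs serve for all of $\mathcal B_i$. Move them slightly to distinct levels and thicken them to thin disjoint balls. Thicken the slices inside these balls and rescale $x$.

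Now the forward orbit of every point of $\mathcal B$ enters $O:=\bigcup O_b$. For a point of $\mathcal B\setminus O$, take a thin flow box in $X\times\Int D^k$ around its segment. In it choose a compactly supported function $\varphi$ which increases strictly along the flow at that point and decreases only inside $O$. For a large multiple $\varphi$ of a finite sum of such functions, $\mu_t+R_t\varphi_t>0$ outside $O$. By (\ref{linear}), the forms $\omega_t+d(\varphi_t\,dg)$ satisfy (2). They satisfy (1) with $F_t+\varphi_t$ in place of $F_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{withtube}]
We fill the holes one at a time. Fix $b$ and let $t\in U$. Let $\Omega$ be the complement in $X$ of $K$ and of the other balls $E_{b'}$. The forms $\omega_t$ are symplectic on $\Omega$ and near $\partial K$. On $K$ we need to achieve $\partial_xF_t>0$.

{\bf Step 1: the gates.} The coordinate $y$ is monotone along the characteristics of the faces $x=\pm1$. Choose a ball $B'\subset\Int B$ and a cube $Q'$ with $Q\subset\Int Q'$ and $N(Q')\subset\Int B'$. Cover the $y$-range of $\{\partial_xF_t\leq0\}$ by the interiors of short intervals $I_1,\dots,I_r\subset\Int I$, of which only consecutive ones meet. Assign the face $x=1$ to even $j$ and the face $x=-1$ to odd $j$.

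If the intervals are short enough, the characteristics of the assigned face, starting at the left endpoint of $I_j$, define symplectic embeddings $\psi^j_{y,t}:B'\to\Int B$ for $y\in I_j$, with $\psi^j_{y,t}(N(Q'))\supset N(Q)$. In the coordinates $(y,w)\mapsto(y,\psi^j_{y,t}(w))$ the form on the face is $\omega_\st$. A thin outer collar of this part of the face is therefore a gate $(0,\ell]\times I_j\times B'$ of $\Omega$, depending smoothly on $t$. For odd $j$ we use the coordinates $(-x,-y)$.

{\bf Step 2: every profile is supplied smoothly in $t$.} By isotopy extension over the ball $U$, we may assume for this step that $K$ and a slightly larger gate do not depend on $t$. Join the gate to the tube and to the overtwisted end by two arcs. Let $\Xi$ be the union of the gate, the arcs, the tube and the end.

The $t$-derivatives of $\omega_t$ have primitives which vanish near the tube and the end and are closed near the gate. By subtracting exact forms we make these primitives vanish also near the gate and at all points of the arcs. Let $t_0$ be the center of $U$. Moser's argument along the radii of $U$ gives a connected neighborhood $\Omega'$ of $\Xi$ and symplectic embeddings $(\Omega',\omega_{t_0})\to(\Omega,\omega_t)$ equal to the identity on the gate. Apply Proposition \ref{supply} to $\Omega'$ and push the resulting form forward.

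{\bf Step 3: filling.} Choose the following functions.
\begin{itemize}
\item Profiles $h(p)v_j(y)$, with $h>0$ on $Q'$ and $\sum v_j>0$ on $\{\partial_xF_t\leq0\}$.
\item A nondecreasing $\varphi(x)$, equal to $0$ near $-1$ and to $1$ near $1$, with $\varphi'>0$ on $\{\partial_xF_t\leq0\}$.
\item A cutoff $\chi(t)\in[0,1]$, supported in $\Int U$ and equal to $1$ on $\{\partial_xF_t\leq0\}$.
\end{itemize}
Put $f_j:=v_j(y)\,h\big(p((\psi^j_{y,t})^{-1}w)\big)$, extended by zero. For a large constant $A$,
\begin{equation}\label{filled}
\partial_xF_t+A\chi\varphi'\sum_jf_j>0\quad\text{on }K\times U.
\end{equation}
For $j=1,\dots,r$ in turn, add $\chi(t)\,d\beta_j$ to $\omega_t$. On $K$ the form $\beta_j$ is $A\varphi f_j\,dy$ for even $j$ and $A(\varphi-1)f_j\,dy$ for odd $j$. On $\Omega$ it is a form from Step 2 which supplies $Ahv_j$ through the $j$-th gate, for the current symplectic forms. The two definitions match along the face.

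The form $\beta_j$ vanishes near the parts of the faces assigned to the other indices, so the later gates are still available after shortening. During the linear homotopy the forms stay symplectic on $\Omega$ and keep the shape $dF\wedge dy+\omega_\st$ on $K$. So they stay in $\cM$. By (\ref{filled}) the final forms are symplectic on $K$, and the other holes are untouched.
\end{proof}

\begin{lem}\label{embtube}
Let $e:Z\to\Omega$ be a proper formally symplectic embedding. If $\Omega\setminus e(Z)$ is connected and contains a tube, then $e$ is isotopic, with compact support, to a symplectic embedding.
\end{lem}

\begin{proof}
Enlarge $Z$ slightly. The formal data give a form $\sigma=\omega+d\beta$, with $\beta$ compactly supported, and a nondegenerate form $\eta$ homotopic to $\omega$ with compact support, both equal to $e_*\omega_Z$ near $e(Z)$.

Proposition \ref{withtube} for $\Omega\setminus e(Z)$ gives a symplectic form $\omega'=\sigma+d\beta'$ on $\Omega$ which is homotopic to $\eta$ and equals $e_*\omega_Z$ on $e(Z)$. Proposition \ref{withtube} for $\Omega$ joins $\omega'$ to $\omega$ in $\cS$. Moser's argument gives a compactly supported isotopy $\phi_\tau$ with $\phi_1^*\omega=\omega'$, and $\phi_1\circ e$ is symplectic.
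\end{proof}

\section{Channels in finite volume}\label{finite}

Each doubling in Lemma \ref{E} wastes a fixed fraction of the volume, and the number of doublings is not controlled. We now use Lemma \ref{embtube} to build a second model, with which the area of a distant box can be passed on in full. Let
\[
\cD:=\{1<|x|<2,\ p\in\Int Q_3\}\cup\{|x|<2,\ |y|<1,\ p\in\Int Q_1\}.
\]
This open set consists of two chambers joined by a neck.

\begin{lem}\label{neck}
There is $b>1$ such that $\cD\cap\{|y|<b\}$, with one singular ball inserted, contains a box $(-2,2)\times[-1,1]\times N(Q_2)$ which is the inclusion near $x=\pm2$.
\end{lem}

\begin{proof}
Put $e(x,y,q,p):=(x,\varphi(x)y,q,\varphi(x)p)$, where $1/3\leq\varphi\leq1$, $\varphi=1/3$ for $|x|\leq5/4$, and $\varphi=1$ for $|x|\geq3/2$. This embeds the box properly in $\cD$. It is formally symplectic, because in $\R^2\times\T\times\R^m$ it is isotopic to the inclusion with compact support.

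Insert a singular ball away from the image. The complement of the image is connected and contains a tube running in the $y$-direction. Apply Lemma \ref{embtube}. The coordinate $y$ is bounded on the resulting box.
\end{proof}

\begin{lem}\label{P}
There is a constant $C_2=C_2(n)$ with the following property. Let a gate $G$ over $Q_{3d}(a)$, of area at least $C_2d$, be linked to a compact box $Z$ of area at least $S+C_2d$, where $S>0$. Then $G$ has a channel at depth $0$ over $Q_d(a)$ of area $S$.
\end{lem}

\begin{proof}
Take $C_2=7b$. We may assume that $a=0$, that $I=[-b,b]$ for both $G$ and $Z$, and that the coordinate $x$ of $Z$ starts at $0$. Then both have length greater than $3d$. Put $Z^u:=Z\cap\{x\geq3d-u\}$.

By a {\em pipe of size} $c\leq d$ we mean a box $(-c,c)\times[-1,1]\times N(Q_c)$ in $\Omega\setminus(G_{2d-c}\cup Z^{2d-c})$ which, up to translations in $x$, continues $G_{2d-c}$ at its left end and $Z^{2d-c}$ at its right end.

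Pipes of every small size exist by Fact \ref{bridge}. Indeed, choose a thin subdomain of $\Sigma$ of area $4c$ which joins the two segments $|y|\leq1$ in question, and parametrize it by the rectangle preserving area.

Suppose we have a pipe of size $c\leq d/2$. Its union with $G_{2d-c}\setminus G_{2d-2c}$ and $Z^{2d-c}\setminus Z^{2d-2c}$ contains a copy of $\cD\cap\{|y|<b\}$ scaled by $(x,p)\mapsto(cx,cp)$. By Lemma \ref{neck} there is a pipe of size $2c$ once a singular ball is inserted. By Lemma \ref{lines}(2) there is one without it. Starting from $c=2^{-i}d$ with $i$ large, we reach a pipe of size $d$.

Over $Q_d$, the union of this pipe with $G_d$ and $Z^d$ is the product of $N(Q_d)$ and a simply connected plane domain of area greater than $S$. That domain contains an area-preserving copy of $(0,S/2]\times[-1,1]$ which is standard near $x=0$.
\end{proof}

To use Lemma \ref{P} we must fill a definite part of $\Omega$ by boxes over prescribed cubes. For $r>0$ put $p_0:=(2r,\dots,2r)$. Call $\{\rho\leq r\}\times N(Q_r(p_0))$ an {\em $r$-block}. It lies in the ball $\{\rho+\sum p_i<3nr\}\subset\C^n$.

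\begin{lem}\label{block}
For every $a\in\R^m$, an $r$-block contains finitely many disjoint compact boxes over $Q_{r/4}(a)$ of total area $r/32$, each embedded by a map of the form (\ref{helix}).
\end{lem}

\begin{proof}
We use the maximum norm. For each $\rho_1\in[r/8,r/4]$ there is $\mathbf k\in\Z^m$ with $|a-\rho_1\mathbf k-p_0|\leq r/8$. These vectors satisfy a common bound $|\mathbf k|\leq k_0$.

Cut $\{r/8\leq\rho\leq r/4\}$ into round annuli of equal area $2s$, with $3sk_0\leq r/4$. For each annulus let $\iota$ embed the disc of area $s$ in its interior, and take the $\mathbf k$ that belongs to $\rho_1=\rho(\iota(0))$. By (\ref{helix}), $\Theta_\iota$ maps $\{\rho\leq s\}\times N(Q_{r/4}(a))$ into the set where $z$ lies in that annulus and
\[
|p-p_0|\leq r/4+r/8+3sk_0<r .
\]
Restrict each $\Theta_\iota$ to a square of area $s/2$ in the disc.
\end{proof}

The next estimate is the main point: its constant does not depend on the geometry of $\Omega$ or on the length of the gate.

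\begin{prop}\label{harvest}
Let $f=hv$ be a profile for a gate $G$ whose cross-section is a ball. There is $\kappa>0$, depending only on $n$, $h$ and $\int v$, such that $\kappa Vf$ is supplied whenever $0<V<\vol\Omega$. The supplying form can be chosen to vanish near a given finite disjoint union $\Gamma$ of properly embedded lines which miss $G$ and may run into the ends.
\end{prop}

\begin{proof}
Below, the $\kappa_i$ are positive constants depending only on $n$ and $h$. Shorten $G$ so that $\vol(\Omega\setminus G)>V$.

{\bf Step 1: the sources.} Cover more than $V/2$ of the volume of $\Omega\setminus G$ by finitely many disjoint Darboux charts, and use a cubical lattice in each. For all small $r$ this gives at least $\kappa_1Vr^{-n}$ disjoint Darboux balls, each containing an $r$-block.

Cover $\supp h$ by at most $\kappa_2r^{-m}$ cubes $Q_{r/8}(a)$ with $a\in\supp h$. Since $n=m+1$, for small $r$ we can allot at least $\kappa_3V/r$ blocks to each $a$. By Lemma \ref{block} we get, for each $a$, boxes over $Q_{r/4}(a)$ of total area at least $\kappa_3V/32$. All these boxes are disjoint.

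Divide each box by Lemma \ref{rooms}, with $A=Q_{r/8}(a)$ and a common small $d$. Call the resulting boxes $Z_j$; the box $Z_j$ lies over $Q_{3d}(a_j)$. Then
\begin{equation}\label{area}
\sum_{j:\ p\in\Int Q_d(a_j)}\operatorname{area}Z_j\geq\kappa_4V\qquad\text{for all }p\in\supp h.
\end{equation}
Give each undivided box its own subinterval of the interval $I$ of the gate, and divide that subinterval in the same way. We obtain disjoint gates
\[
G^j=(\ell/4,\ell/2]\times I_j\times N(Q_{3d}(a_j))
\]
of $\Omega\setminus G_{\ell/4}$. The areas of $G^j$ and $Z_j$ are bounded below independently of $d$. Take $d$ so small that they all exceed $2C_2d$.

{\bf Step 2: the links.} Prolong the core of $G^j$ inside $G$ up to $x=3\ell/4$. The germ of the inclusion along its end torus can be joined to the germ of $Z_j$ along the left end of the core of $Z_j$, through germs of symplectic embeddings in $\Omega\setminus G_{\ell/2}$, as follows. First translate $p$ to make the torus a small product torus. Then carry it, inside a small moving Darboux ball, to the ball containing $Z_j$. Finally use translations, the germs (\ref{germs}), and linear symplectic maps of the $(x,y)$-plane.

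The initial and final tori both have action $a_j$ in their Darboux charts. So every loop in $\T$ sweeps out total area zero. As $2m+1<2n$, small Hamiltonian perturbations make the moving tori pairwise disjoint at each time.

Extend these paths of germs to a compactly supported diffeotopy of $\Omega\setminus G_{\ell/2}$, and apply it to the prolonged cores. We get disjoint cylinders, the $j$-th of which joins the core of $G^j$ to the core of $Z_j$. A small enough sub-box of $Z_j$ at the left end of its core meets these cylinders only in the end torus. Expand this sub-box onto $Z_j$ by a diffeotopy supported near $Z_j$, linear in $(x,y,p)$ near the end torus and preserving the line of the core. This pushes the cylinders out of $Z_j$. By Fact \ref{lift} and the vanishing of the swept areas, the cylinders are formally Lagrangian. So each $G^j$ is linked to $Z_j$.

{\bf Step 3: the channels.} Apply Lemma \ref{P} to the pairs $(G^j,Z_j)$ one after another, each time in the complement of the channels already built and of the pairs and links not yet used. We get disjoint channels at depth $\ell/4$ over the cubes $Q_d(a_j)$, of areas $\frac12\operatorname{area}Z_j$. Move them off $\Gamma$ by Lemma \ref{lines}(1), applied in $\Omega\setminus G_{\ell/4}$. By (\ref{area}) and Lemma \ref{flux}(1), any $\kappa$ with $2\kappa\max h\int v<\kappa_4$ works.
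\end{proof}

\begin{lem}\label{family}
Let $\omega_t$, $t\in D^k$, be a smooth family of symplectic forms on $\Omega$, each of volume greater than $V>0$. Suppose they agree on an overtwisted end and on a gate whose cross-section is a ball. For a profile $f=hv$ there is $\kappa'>0$, depending only on $n$, $k$ and $f$, such that $\kappa'Vf$ is supplied by a smooth family $\beta_t$.
\end{lem}

\begin{proof}
After shortening the gate $G$, we can find finitely many disjoint coordinate cubes in $\Omega\setminus G$ of total volume greater than $V$ for all $t$. Cut them into thin parallel slabs, shrink these slightly, and color them cyclically by $c=0,\dots,k$. If the slabs are thin enough, each color has volume greater than $V/(k+2)$ for all $t$.

Choose disjoint intervals $I_c\subset\Int I$ and functions $v_c\geq0$ supported in $\Int I_c$ with $\int v_c=\int v$. The sets $G^c=(\ell/2,\ell]\times I_c\times B$ are gates of $\Omega\setminus G_{\ell/2}$. Let $\Xi_c$ be a connected closed set made of $G^c$, the slabs of color $c$, finitely many arcs, and one ray which eventually follows a Liouville trajectory down the overtwisted end. We choose the $\Xi_c$ pairwise disjoint. Put $\kappa':=\kappa/(k+2)$, with $\kappa$ from Proposition \ref{harvest}.

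By induction on $c$ we construct a finite open cover of $D^k$ and, for each member of it, a 1-form which supplies $\kappa'Vhv_c$ through $G^c$ for all $t$ in that member. The supports of the forms of color $c$ will miss those of earlier colors and all $\Xi_{c'}$ with $c'>c$.

Let $\Omega_c$ be the union of a thin neighborhood of $\Xi_c$ and a deep open part of the end, both disjoint from the earlier supports. The later sets $\Xi_{c'}$ meet $\Omega_c$ only in properly embedded lines. For each $t$, Proposition \ref{harvest} gives a suitable form on $(\Omega_c,\omega_t)$. Nondegeneracy is an open condition, so the same form works for nearby $t$. Compactness of $D^k$ completes the induction.

Since $D^k$ has dimension $k$, it has an open cover $U_0,\dots,U_k$ in which each $U_c$ is a finite disjoint union of open sets, each contained in a member of the $c$-th cover. This gives forms $\beta_{c,t}$, locally constant in $t\in U_c$. Extend them over $G_{\ell/2}$ as $\kappa'Vh\nu_c$, where $\nu_c$ is closed and interpolates between $v\,dy$ and $v_c\,dy$, as in Lemma \ref{flux}.

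For a partition of unity $\chi_c$ subordinate to the $U_c$, put $\beta_t:=\sum\chi_c(t)\beta_{c,t}$. The forms $\omega_t+s\,d\beta_t$ are symplectic on $G_{\ell/2}$ by (\ref{top}), and elsewhere because different colors have disjoint supports.
\end{proof}

\section{Symplectic forms in finite volume}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eta_t\in\cA$, $t\in D^k$, lie in $\cS$ outside the interior of a smaller concentric disc $D'$. Let $\chi(t)\in[0,1]$ equal $1$ on $D'$ and vanish near $\partial D^k$. For $k=0$ take $D'=D^0$ and $\chi=1$.

Choose $V$ with $0<2V<\int_X\sigma^n$. Deep in the overtwisted end, away from all supports, choose a Darboux chart $[-3,3]\times I\times B$ of volume less than $V$. Put $K:=[-1,1]\times I\times B$, and fix a nonzero profile $f=hv$.

{\bf Step 1: borrowing.} Attach $[-1,\infty)\times\{f>0\}$ to $X\setminus K$ along the left face of $K$, and call the result $X^+$. The forms $\sigma$ and $\eta_t$ extend to $X^+$ by the standard form, and $X^+$ contains a tube. By Proposition \ref{withtube} there is a homotopy $\eta_{t,\tau}$ on $X^+$ from $\eta_t$ to a family in $\cS(X^+)$, constant for $t\notin D'$. The open sets
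\[
X_s:=(X\setminus K)\cup\{-1\leq x<-1+sf\}
\]
exhaust $X^+$. Fix $A$ such that the homotopy and the final primitives are supported in a compact subset of $X_A$.

Let $\varphi(x)$ vanish for $x\leq-2$ and for $x\geq1/2$, equal $1$ near $x=-1$, and be monotone on either side of $-1$. Define a diffeomorphism $j_s:X\setminus K\to X_s$ by $x\mapsto x+s\varphi f$ on the part $x<-1$ of the chart, and by the identity elsewhere. Then $j_s^*\sigma=\sigma+s\,d(\varphi f\,dy)$.

If a form $\zeta$ on $X^+$ equals $\sigma$ outside a compact subset of $X_s$, let $\zeta^{[s]}$ be the form $j_s^*\zeta$, extended over $K$ by $\sigma+s\,d(\varphi f\,dy)$. Let $\xi$ be the 2-form equal to $-A\varphi'f\,dx\wedge dy$ on $K$ and to zero elsewhere. Its coefficient is nonnegative. The families
\[
\eta_t^{[\tau A\chi(t)]}+\tau\chi(t)\xi\qquad\text{and}\qquad\eta_{t,\tau}^{[A\chi(t)]}+\chi(t)\xi,\qquad\tau\in[0,1],
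\]
are nondegenerate on $X$. Together they form a homotopy in $\cA$ from $\eta_t$ to $\omega_t+\chi(t)\xi$, where $\omega_t:=\eta_{t,1}^{[A\chi(t)]}$. The forms $\omega_t$ differ from $\sigma$ by differentials of compactly supported forms, and they are symplectic on $X\setminus K$ and near $\partial K$.

{\bf Step 2: paying back.} We shall deform $\omega_t$ by exact compactly supported forms, keeping it symplectic on $X\setminus K$, so that on $K$ it always has the shape
\begin{equation}\label{debt}
\sigma+\chi(t)\,d\big((A\varphi+r(1-\varphi))f\,dy\big),\qquad0\leq r\leq A .
\end{equation}
At present $r=0$. The coefficient of $dx\wedge dy$ in (\ref{debt}) is $1+\chi(A-r)\varphi'f$, which is at most $1$. So $\int_K\omega_t^n<V$. By Stokes' theorem,
\[
\vol(X\setminus K,\omega_t)=\int_X\sigma^n-\int_K\omega_t^n>V
\]
for all $t$ and at every stage.

On the face $x=1$, the characteristics of (\ref{debt}) follow the Hamiltonian flow of a multiple of $v(y)h(p)$. This flow preserves $B$ and $p$. A thin collar of the face is therefore a gate of $X\setminus K$ with cross-section $B$, in whose coordinates $f$ is unchanged. By isotopy extension we may treat this gate as independent of $t$.

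Let $\kappa'$ be the constant of Lemma \ref{family}, and choose an integer $N$ with $A/N\leq\kappa'V$. That lemma gives forms $\beta_t$ supplying $(A/N)f$. Extend them over $K$ by $(A/N)(1-\varphi)f\,dy$ and add $\chi(t)\,d\beta_t$ to $\omega_t$. This raises $r$ by $A/N$. Neither $\kappa'$ nor $V$ depends on the stage, so we can repeat this $N$ times and reach $r=A$. Then the coefficient of $dx\wedge dy$ on $K$ is $1$, and $\omega_t\in\cS$.

Throughout Step 2 the forms $\omega_t+\chi(t)\xi$ are nondegenerate, since their coefficient on $K$ is $1-\chi r\varphi'f\geq1$. At the end we scale $\xi$ down to zero, which keeps the coefficient at least $1$. All the homotopies are constant where $\chi=0$. So $\eta_t$ is homotopic in $\cA$, relative to $\partial D^k$, to a family in $\cS$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Write $\omega_1-\omega_0=d\beta$. The form $\beta$ is closed near $B$, so we can make it vanish there. Since $SO(2n)/U(n)$ is simply connected, the homotopy of nondegenerate forms can be made constant near $B$. After the replacement, the two forms therefore lie in the same space $\cS$ and in the same component of $\cA$. By Theorem \ref{main} they are joined by a path in $\cS$, and Moser's argument applies.
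\end{proof}

\begin{proof}[Proof of Corollary \ref{emb}]
The inequality is necessary, because a compact set misses part of the end. Conversely, repeat the proof of Lemma \ref{embtube} with Theorem \ref{main} in place of Proposition \ref{withtube}. This is allowed, because
\[
\int_{X\setminus e(Z)}\sigma^n=\vol X-\vol Z>0 .
\]
For the last statement, scale the star-shaped domains down and place them in disjoint Darboux balls. This embedding is formally symplectic and has connected complement.
\end{proof}

\begin{thebibliography}{MNPS}
\bibitem[Av]{Av} R. Avdek, Combinatorial Reeb dynamics on punctured contact 3-manifolds, Geom. Topol. 27 (2023).
\bibitem[ALZ]{ALZ} R. Avdek, Y. Li and Z. Zhou, Algebraic overtwistedness of contact $(+1)$-surgeries via augmented Floer theories, arXiv:2610.19333.
\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, Existence and classification of overtwisted contact structures in all dimensions, Acta Math. 215 (2015).
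\bibitem[BN]{BN} F. Bourgeois and K. Niederkr\"uger, Towards a good definition of algebraically overtwisted, Expo. Math. 28 (2010).
\bibitem[BvK]{BvK} F. Bourgeois and O. van Koert, Contact homology of left-handed stabilizations and plumbing of open books, Commun. Contemp. Math. 12 (2010).
\bibitem[CKS]{CKS} R. Casals, A. Keating and I. Smith, Symplectomorphisms of exotic discs, arXiv:1703.05403.
\bibitem[CMP]{CMP} R. Casals, E. Murphy and F. Presas, Geometric criteria for overtwistedness, J. Amer. Math. Soc. 32 (2019).
\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, {\em From Stein to Weinstein and Back}, Amer. Math. Soc., 2012.
\bibitem[E1]{E1} Y. Eliashberg, Classification of overtwisted contact structures on 3-manifolds, Invent. Math. 98 (1989).
\bibitem[E2]{E2} Y. Eliashberg, Invariants in contact topology, Proc. ICM Berlin 1998, Vol. II.
\bibitem[EMi]{EMi} Y. Eliashberg and N. Mishachev, {\em Introduction to the $h$-Principle}, Amer. Math. Soc., 2002.
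\bibitem[EM1]{EM1} Y. Eliashberg and E. Murphy, Lagrangian caps, Geom. Funct. Anal. 23 (2013); arXiv:1303.0586.
\bibitem[EM2]{EM2} Y. Eliashberg and E. Murphy, Making cobordisms symplectic, J. Amer. Math. Soc. 36 (2023); arXiv:1504.06312.
\bibitem[Gr1]{Gr1} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, Invent. Math. 82 (1985).
\bibitem[Gr2]{Gr2} M. Gromov, {\em Partial Differential Relations}, Springer, 1986.
\bibitem[LM]{LM} F. Lalonde and D. McDuff, The classification of ruled symplectic 4-manifolds, Math. Res. Lett. 3 (1996).
\bibitem[M1]{M1} D. McDuff, Applications of convex integration to symplectic and contact geometry, Ann. Inst. Fourier 37 (1987).
\bibitem[M2]{M2} D. McDuff, Examples of symplectic structures, Invent. Math. 89 (1987).
\bibitem[Mu]{Mu} E. Murphy, Closed exact Lagrangians in the symplectization of contact overtwisted disks, preprint, 2013.
\bibitem[MNPS]{MNPS} E. Murphy, K. Niederkr\"uger, O. Plamenevskaya and A. Stipsicz, Loose Legendrians and the plastikstufe, Geom. Topol. 17 (2013).
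\bibitem[Y]{Y} M.-L. Yau, Vanishing of the contact homology of overtwisted contact 3-manifolds (with an appendix by Y. Eliashberg), Bull. Inst. Math. Acad. Sin. (N.S.) 1 (2006).
\end{thebibliography}

\end{document}
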